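\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{question}[problem]{Question}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\SL}{{\rm SL}}\newcommand{\GL}{{\rm GL}}\newcommand{\SU}{{\rm SU}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\G}{\Gamma}\newcommand{\g}{\gamma}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}\newcommand{\fa}{\mathfrak a}

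\begin{document}
\title[Division algebras of even degree]{The Congruence Subgroup Problem for Division Algebras of Even Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra of even degree over a number field. We prove Serre's congruence subgroup conjecture for the $S$-arithmetic subgroups of $\SL_1(D)$ of rank at least two, apart from one family of lattices in $\SL_3(\mathbb H)$. For instance, when $n\geq 4$ is even, the co-compact lattices $\SL_1(\cO)$ in $\SL_n(\R)$, with $\cO$ an order in a division algebra over $\Q$, have trivial congruence kernel.

The proof collects rigidity from the lattices which the arithmetic group cuts out in smaller groups of rank at least two: first tori, and then forms of $\SL_2$. Given the Margulis--Platonov conjecture, it also covers most unitary groups over division algebras.
\end{abstract}

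\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be an absolutely almost simple, simply connected group over a number field $K$. Call a finite set $S$ of places \emph{admissible} if it contains the archimedean places and $G$ is isotropic at each finite place in $S$. The \emph{congruence kernel} $C^S(G)$ is the kernel of the map from the profinite completion of $\G=G(O_S)$ to its congruence completion. This paper is concerned with the following conjecture from \cite{S1}.

\begin{problem}[Serre, 1970]\label{serre}
Show that $C^S(G)$ is finite whenever $S$ is admissible and $\rank_SG=\sum_{v\in S}\rank_{K_v}G$ is at least two.
\end{problem}

For $K$-isotropic groups this is a theorem of Raghunathan \cite{Rag}, following \cite{BMS} and \cite{S1}. Kneser \cite{K}, Rapinchuk and Tomanov \cite{T} settled many anisotropic types (see \cite{PlR1}, Chapter 9). The basic case left open, which the survey \cite{PR1} describes as looking inaccessible, is this one.

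\begin{question}\label{division}
Does Serre's conjecture hold for the group $\SL_1(D)$ of elements of reduced norm one in a division algebra $D$?
\end{question}

The results on $\SL_1(D)$ that we know of in the literature require $S$ to be \emph{infinite}. Prasad and Rapinchuk \cite{PR2} treat sets containing a generalised arithmetic progression, and Rapinchuk \cite{Rap} has recently treated sets of positive Dirichlet density. For finite $S$ see the experiments in \cite{Ch}. We answer Question \ref{division} in even degree, with one exception.

\begin{theorem}\label{even}
Let $D$ be a central division algebra of even degree over a number field $K$, let $G=\SL_1(D)$, and let $S$ be admissible with $\rank_SG\geq2$. Exclude the case where $K=\Q$, $S=\{\infty\}$ and $D\otimes\R\simeq M_3(\mathbb H)$. Then $C^S(G)$ is finite, of order dividing the number of roots of unity in $K$. It is trivial if $S$ contains a finite place, or a real place at which $D$ splits.
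\end{theorem}

Recall the Margulis--Platonov property (MP): every non-central normal subgroup of $G(K)$ is the inverse image of an open normal subgroup of $\prod G(K_v)$, where $v$ runs over the finite places at which $G$ is anisotropic. It is known for inner forms of type $A$ (\cite{PR1}, \S3.5). A proof for all groups over number fields is given in the preprint \cite{OA}. We keep (MP) as a hypothesis for outer forms, so that nothing below depends on that preprint.

\begin{theorem}\label{unitary}
Let $G=\SU_m(D,h)$, where $m\geq2$ and $h$ is a non-degenerate hermitian form over a division algebra $D$, of any degree, with an involution of the second kind. Assume {\rm(MP)}, and let $S$ be admissible with $\rank_SG\geq2$. Exclude the case where $G$ is isotropic at only one $v\in S$ and $G(K_v)$ is $\SL_3$ of a division algebra. Then $C^S(G)$ is finite.
\end{theorem}

Both theorems come from one statement about groups with an involution.

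\begin{notation}
Let $\theta$ be a $K$-automorphism of $G$ of order two. For $v\in S$, take the largest dimension of a $K_v$-split torus of $G$ on which $\theta$ acts by inversion. The sum of these dimensions is denoted $\rank_S(G,\theta)$.
\end{notation}

\begin{theorem}[Main result]\label{main}
Let $G$ be of type $A$ and satisfy {\rm(MP)}, and let $S$ be admissible. Suppose that the adjoint group has a $K$-point $\theta$ of order two with $\rank_S(G,\theta)\geq2$. Then $C^S(G)$ is central in the $S$-arithmetic completion of $G(K)$, and hence finite.
\end{theorem}

Most of the work lies in type $A_1$, which we prove first. We need it over arbitrary number fields even when $G$ is defined over $\Q$.

\begin{theorem}\label{quaternion}
Let $B$ be a quaternion division algebra over a number field, $G=\SL_1(B)$, and $S$ admissible with $\rank_SG\geq2$. Then $C^S(G)$ is central.
\end{theorem}

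Here are two consequences for lattices in Lie groups.

\begin{corollary}\label{SLn}
Let $n\geq4$ be even, and let $\cO$ be an order in a central division algebra of degree $n$ over $\Q$ which splits over $\R$. Every subgroup of finite index in the co-compact lattice $\SL_1(\cO)<\SL_n(\R)$ is a congruence subgroup.
\end{corollary}

\begin{corollary}\label{products}
If $a+b\geq2$, every irreducible lattice in $\SL_2(\R)^a\times\SL_2(\C)^b$ has finite congruence kernel.
\end{corollary}

The step from Theorem \ref{quaternion} to Theorem \ref{main} is in the spirit of Chatterji and Venkataramana \cite{CV}. They cannot argue on their discrete group directly, so they restrict to a subgroup of rank at least two which it meets in a lattice. Rigidity of that lattice makes a certain object invariant. The isotropy of the object is a group, and the various conjugates force it to be everything. They also produce the subgroups they need by adjoining a generic conjugate of an element of simple shape. Both devices have analogues in that step, though we use none of their theorems.

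In the proof of Theorem \ref{main}, the object is an element $\theta(c)^{-1}c$ of the congruence kernel. It is a limit of rational elements $\theta(g)^{-1}g$. Each of these is a product of $\theta$ and a generic conjugate of $\theta$, and so lies in a form $H$ of $\SL_2$ over an extension of $K$. We arrange that $H$ has rank at least two. Theorem \ref{quaternion} for $H$ then puts an unbounded element into the isotropy group. As $H$ varies, these elements generate a whole local factor $G(K_q)$.

In the proof of Theorem \ref{quaternion}, we work with the maximal tori. If the congruence kernel is not central, a random element of the profinite completion has a centraliser which is very small modulo suitable primes (Proposition \ref{small}). But by Dirichlet's theorem a typical $\g\in\G$ commutes with a second, independent unit. We cannot write this unit down. However, its spinor norm is a divisor of $({\rm tr}\,\g)^2-4$ subject to quadratic residue conditions, and a sieve shows that the unit is often a non-square modulo one of our primes (Proposition \ref{units}). The two statements are incompatible.

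Some other ingredients also have a history. The use of centralisers in the arithmetic completion to prove centrality is due to Prasad and Rapinchuk \cite{PR2}, whose theorem for infinite $S$ we quote. Quotients of the congruence kernel which are powers of a simple group were studied in \cite{PlR2}. The residue conditions on divisors are those of R\'edei, and our count is an upper bound in the spirit of \cite{S2} and \cite{FK}. Products of two reflections go back to \cite{K}.

We do not solve Problem \ref{serre} completely. Besides the excluded cases, our results say nothing about $\SL_1(D)$ and $\SU_1(D)$ in odd degree, or about types $D_4$ and $E_6$. The classification of finite simple groups enters through (MP) and through \cite{Ro}.

\section{Preliminaries on congruence kernels and on counting}

In this section $S$ is admissible and $\rank_SG\geq1$. The main point is Proposition \ref{active}, which reduces centrality to a question about one prime at a time.

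\subsection{Known Results on the Congruence Kernel.}

Let $\wh G$ be the completion of $G(K)$ with respect to the subgroups of finite index in $\G$. It contains the profinite completion $\wh\G$ as a compact open subgroup. By strong approximation there is an exact sequence
\[1\to C\to\wh G\stackrel{\pi}{\to}G(\mathbb A_S)\to1,\]
where $C=C^S(G)$ and $\mathbb A_S$ is the ring of ad\`eles away from $S$. Let $C_0$ be the closure of $[C,\wh G]$, so that $C$ is central exactly when $C_0=1$. Put
\[\mu=C/C_0,\qquad \wt G=\wh G/C_0,\qquad\wt\G=\wh\G/C_0.\]
The $q$-component of an element of $\wh G$ or $\wt G$ is that of its image in $G(\mathbb A_S)$.

\begin{theorem}[Prasad--Rapinchuk]\label{PR} Assume {\rm(MP)}.
\begin{enumerate}
\item The group $\mu$ is finite, of order dividing the number of roots of unity in $K$. It is trivial if $S$ contains a finite place, or a real place $v$ with $G(K_v)$ not simply connected {\rm(\cite{PR1}, \S3.6 and Theorem 3)}.
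\item Let $S'\supseteq S$ contain no finite place where $G$ is anisotropic. Suppose it contains all but finitely many of the primes which split completely in some finite Galois extension of $K$. Then $C^{S'}(G)=1$ {\rm(\cite{PR2}, Theorem B)}.
\end{enumerate}
\end{theorem}

We assume (MP) from now on. Let $q\notin S$ be a prime at which $G$ splits. Then $G(K_q)$ is perfect and its proper normal subgroups are central. By a theorem of Tits \cite{P}, its proper open subgroups are compact. Let $\wt G_q$ be the closed commutator subgroup of the inverse image of $G(K_q)$ in $\wt G$. It is normal in $\wt G$ and maps onto $G(K_q)$.

\begin{lemma}\label{local}
A closed subgroup of $\wt G$ whose image contains $G(K_q)$ contains $\wt G_q$. Consequently $\wt G_q$ has no non-trivial finite or abelian continuous quotient, and it commutes with every element of $\wt G$ whose $q$-component is central.
\end{lemma}

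\begin{proof}
Since $\mu$ is central, a commutator in $\wt G$ depends only on the images of its two entries. This gives the first assertion, and the second follows. If $x$ has central $q$-component, then $u\mapsto[x,u]$ is a continuous homomorphism $\wt G_q\to\mu$, hence trivial.
\end{proof}

\subsection{Active Primes.}

\begin{notation}\label{not:Y}
Suppose that $C_0\neq1$. Fix a finite simple quotient $F$ of $C_0$, and a finite non-empty set $\cN$ of open normal subgroups of $C_0$ with quotient $F$. Let $I$ be the set of their conjugates under $\wh G$, let $N_\infty$ be the intersection of all members of $I$, and put $Y=C_0/N_\infty$.

If $F$ is non-abelian, then $Y=\prod_{i\in I}F_i$ with $F_i\simeq F$, and $\wt G$ permutes $I$. If $F=\Z/\ell$, then $Y$ is an $\F_\ell$-vector space on which $\wt G$ acts. A prime $q\notin S$ at which $G$ splits is \emph{active} if $\wt G_q$ acts non-trivially on $I$ in the first case, or on $Y$ in the second.
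\end{notation}

\begin{proposition}\label{active}
Suppose that $C_0\neq1$, and let $M/K$ be a finite Galois extension. Infinitely many primes which split completely in $M$ are active.
\end{proposition}

\begin{proof}
We may assume that $G$ splits over $M$. Suppose the assertion is false. Let $\mathcal P$ be the set of inactive primes outside $S$ which split completely in $M$, and put $S'=S\cup\mathcal P$. We work in $J=\wh G/N_\infty$ and write $C'=C/N_\infty$.

Let $q\in\mathcal P$. The inverse image of $\wt G_q$ in $J$ acts on $Y$ by inner automorphisms. This is clear if $F$ is abelian. Otherwise each $F_i$ is preserved, and $\wt G_q\to{\rm Out}(F_i)$ is trivial by Lemma \ref{local}. So the centraliser of $Y$ in this inverse image is a central extension of $\wt G_q$. Its closed commutator subgroup $\Lambda_q$ is topologically perfect, is normal in $J$, and maps onto $\wt G_q$.

If $x\in J$ and $[x,\Lambda_q]$ lies in the centre of $\Lambda_q$, then $u\mapsto[x,u]$ is a homomorphism on $\Lambda_q$, so $x$ centralises $\Lambda_q$. Applied to $x\in\Lambda_q\cap C'$, this shows that $\Lambda_q\cap C'$ is central in $\Lambda_q$. Applied again, it shows that every $x$ with trivial $q$-component centralises $\Lambda_q$.

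Let $\Lambda$ be the closed subgroup generated by the $\Lambda_q$, $q\in\mathcal P$. Then $J/\Lambda$ is an extension of $G(\mathbb A_{S'})$ by $C'\Lambda/\Lambda$. The inverse image in it of $\prod_{v\notin S'}G(O_v)$ is a profinite group in which $G(O_{S'})$ is dense. By Theorem \ref{PR}(2) we get $C'\subseteq\Lambda$. Thus $C'$ is centralised both by $\Lambda$ and by all elements whose components in $\mathcal P$ are trivial. These generate $J$. Hence $C_0\subseteq N_\infty$, which is absurd.
\end{proof}

\subsection{A Consequence of the Howe--Moore Theorem.}

The group $\G$ is a lattice in $G_S=\prod_{v\in S}G(K_v)$.

\begin{lemma}\label{mixing}
Let $\G'<\G$ have finite index, let $\g_0\in\G$, and let $f_1,f_2$ be bounded measurable functions of compact support on $G_S$. As $a\to\infty$ in $G_S$,
\[\sum_{\g\in\g_0\G'}\int_{G_S}f_1(g)f_2(\g^{-1}ga)\,dg\longrightarrow\frac{\int f_1\int f_2}{{\rm vol}(\G'\backslash G_S)}.\]
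In particular, if $O$ is a neighbourhood of the identity, then $\g_0\G'$ meets $OaO$ for all large $a$.
\end{lemma}

\begin{proof}
The sum is a matrix coefficient of $L^2(\G'\backslash G_S)$. Let $v\in S$ be a place where $G$ is isotropic. By strong approximation the closure of $\G'G(K_v)$ has finite index in $G_S$, so it equals $G_S$ because $S$ is admissible. Hence only constants are fixed by $G(K_v)$, and the theorem of Howe and Moore \cite{HM} applies. Compact factors are handled as in \cite{CV}, Lemma 1.
\end{proof}

\subsection{Some Analytic Estimates.}

\begin{notation}
Let $\Sigma$ be a finite set of places, containing those above $2$ and $\infty$, such that $R=O_\Sigma$ is a principal ideal domain. It is a lattice in $K_\Sigma=\prod_{v\in\Sigma}K_v$. For $\lambda\in K_\Sigma^\times$ put $|\lambda|=\prod|\lambda_v|_v$, with normalised absolute values. Thus $|d|$ is the order of $R/dR$ for $0\neq d\in R$. We also write $|p|$ for the norm of an ideal $p$. A \emph{box} is a product of balls $\Omega_v\subset K_v$, $v\in\Sigma$. Put $\delta=1/[K:\Q]$.
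\end{notation}

\begin{lemma}\label{sieve}
There is $\beta_0\in(0,\delta]$, depending only on $K$, with the following property. Fix a box $\Omega$. Let $\lambda\in K_\Sigma^\times$ and $c,n\in R$ with $n\ne0$. Put $\mathcal T=\lambda\Omega\cap(c+nR)$ and $X=|\lambda|/|n|$.
\begin{enumerate}
\item $\#\mathcal T=\kappa X+O(1+X^{1-\delta})$, where $\kappa=\kappa(\Omega)>0$.
\item Let $1\leq y\leq X^{\beta_0}$. For each prime $p\nmid n$ of $R$ with $|p|\leq y$, let $h_p:R/p\to[0,1]$ have mean $\bar h_p\leq2/|p|$. Then
\[\sum_{t\in\mathcal T}\prod_p(1-h_p(t))\ll X\prod_p(1-\bar h_p).\]
\end{enumerate}
The implied constants depend only on $K$, $\Sigma$ and $\Omega$.
\end{lemma}

\begin{proof}
(1) Divide by $n$ and by a suitable unit. By the unit theorem we may assume that $\lambda/n$ is the product of an element of a fixed compact set and the real dilation by $X^\delta$ at the archimedean places. The finite places in $\Sigma$ then confine us to a coset of one of finitely many fractional ideals. We are counting the points of this coset in a dilated convex body, and (1) follows.

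(2) For a rational prime $l$, put $1-H_l=\prod_{p|l}(1-h_p)$. Its mean is at least $(1-2/l)^{[K:\Q]}$, and $H_2=0$. Take the upper bound sieve weights $w_k$ of dimension $2[K:\Q]$ (\cite{IK}, Lemma 6.3). They satisfy $|w_k|\leq1$ and are supported on $k\leq y^s$, where $s$ depends only on $K$. The inequality
\[\prod_l(1-H_l)\leq\sum_kw_k\prod_{l|k}H_l\]
holds when all $H_l\in\{0,1\}$. Both sides are affine in each $H_l$, so it holds for $H_l\in[0,1]$. Sum it over $\mathcal T$, using (1) in each residue class. The main term is $O(X\prod(1-\bar h_p))$ by the lemma quoted. The error is $O(y^{s([K:\Q]+1)}X^{1-\delta})$. As $\prod(1-\bar h_p)\gg(\log2y)^{-2}$, this is acceptable for small $\beta_0$.
\end{proof}

For a non-trivial quadratic Hecke character $\chi$ of $K$, put $P(y,\chi)=\sum_{|p|\leq y}\chi(p)/|p|$. The next lemma is standard.

\begin{lemma}\label{Lvalue}
Let $Q\geq3$, and let the conductor of $\chi$ have norm at most $Q$.
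\begin{enumerate}
\item $P(z,\chi)\leq P(Q,\chi)+O(1)$ for all $z\geq Q$.
\item With at most one exception $\chi$ for each $Q$, we have $L(1,\chi)\gg\exp P(Q,\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma_y=1+1/\log y$. Mertens' estimates give $\log L(\sigma_y,\chi)=P(y,\chi)+O(1)$. For $1\leq\sigma\leq2$ the Hadamard product gives
\[\frac{L'}{L}(\sigma,\chi)=\sum_\rho{\rm Re}\frac1{\sigma-\rho}+O(\log Q),\]
where $\rho$ runs over the non-trivial zeros. All terms of the sum are non-negative. Integrating from $\sigma_z$ to $\sigma_Q$ gives (1).

At most one of our characters has a zero within $c/\log Q$ of $1$, for a suitable $c=c(K)>0$. This follows from Lemma 3 of \cite{St}, applied to the biquadratic extension cut out by two of them. For the other characters and $1\leq\sigma\leq\sigma_Q$, each term of the sum is at most a constant times its value at $\sigma_Q$. At $\sigma_Q$ the sum is $O(\log Q)$. Integrating from $1$ to $\sigma_Q$ gives (2).
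\end{proof}

\section{Proof of the quaternion case (Theorem \ref{quaternion})}

Let $\cO$ be a maximal $O_S$-order in $B$, and $\G=\SL_1(\cO)$. Let $S_0$ be the set of places in $S$ where $B$ splits. Thus $\#S_0\geq2$, and the other places in $S$ are real. We suppose that $C_0\neq1$ and look for a contradiction.

\subsection{Centralisers of Random Elements.}

In Notation \ref{not:Y}, take for $\cN$ a single conjugacy class under $\wh\G$. Choose an open normal subgroup $U_0$ of $\wh\G$ with $U_0\cap C_0=\bigcap\cN$. Let $\wt\G_0$ be its image in $\wt\G$, and put $e=2[\wt\G:\wt\G_0]$. For $N\in\cN$, the projection $C_0\to C_0/N$ extends to the inverse image $U_0C_0$ of $\wt\G_0$.

Let $\mathcal Q$ be the set of active primes $q$ such that $|q|\equiv1\pmod{4e}$ and the residue characteristic of $q$ does not divide $6e\cdot\#\mu\cdot\#F$. It is infinite by Proposition \ref{active}. For $q\in\mathcal Q$, identify $\SL_1(\cO_q)$ with $\cK=\SL_2(O_q)$, and denote reduction to $\SL_2(\F_q)$ by a bar. Fix $\zeta\in\F_q^\times$ of order $2e$ and put $t_q=\zeta+\zeta^{-1}$.

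If $\bar x$ has trace $t_q$, its centraliser is isomorphic to $\F_q^\times$. The subgroup $\langle\bar x\rangle$ contains $-1$ and consists of squares in the centraliser. Call $x\in\wh\G$ \emph{$q$-special} if $\bar x$ has trace $t_q$ and $x$ commutes with some $z\in\wh\G$ for which $\bar z$ is a non-square in the centraliser of $\bar x$. By compactness, the $q$-special elements form a closed set.

\begin{proposition}\label{small}
For $q\in\mathcal Q$, the $q$-special elements have relative Haar measure at most $\epsilon(q)$ in each coset of $C_0$ in $\wh\G$, where
\[\epsilon(q)\ll|q|^6\,2^{-(|q|-1)/4e}\]
with a constant independent of $q$.
\end{proposition}

\begin{proof}
($1^o$) \emph{A finite quotient.} Let $p_0$ be the residue characteristic of $q$. Let $\wt\cK\subset\wt G_q$ be the closed commutator subgroup of the inverse image of $\cK$ in $\wt G$. It is topologically perfect and maps onto $\cK$. A non-trivial finite quotient of it involves ${\rm PSL}_2(\F_q)$, so has order divisible by $p_0$. Therefore $\wt\cK\subseteq\wt\G_0$.

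Let $\Delta$ be the group of elements of $\wt\G_0$ with trivial $q$-component. It commutes with $\wt G_q$, and $\wt\G_0=\wt\cK\Delta$. Since $\#\mu$ is prime to $p_0$, each pro-$p_0$ subgroup of $\cK$ has a unique pro-$p_0$ lift to $\wt G$, and this lift lies in $\wt\cK$. Let $\wt\cK_2$ be the lift of the principal congruence subgroup of level $q^2$. Put $\wt\G_1=\wt\cK_2\Delta$, and let $\wh\G_1$ be its inverse image. This is a normal subgroup of $\wh\G$ of index $O(|q|^6)$.

Let $a\in\wt G_q$ lift ${\rm diag}(\varpi,\varpi^{-1})$, where $\varpi$ is a uniformiser. Put
\[\cN_q=\{kaN:k\in\wt\cK,\ N\in\cN\},\qquad N_q=\textstyle\bigcap\cN_q,\qquad Y_q=C_0/N_q.\]
The set $\cN_q$ is finite and stable under $\wt\G$. For $k\in\wt\cK$ we have $(ka)^{-1}\wt\G_1ka\subseteq\wt\G_0$. Hence the projection $C_0\to C_0/N$ extends to $\wh\G_1$ for every $N\in\cN_q$.

Let $\Phi$ be the intersection of the kernels of all continuous surjections $\wh\G_1\to F$. Then $\Phi\cap C_0\subseteq N_q$. The group $\wh\G_1/\Phi C_0$ is a power of $F$, and it is a quotient of $\Delta$ because $p_0\nmid\#F$. Now $\Delta$ is an extension of $\wt\G_0/\wt\cK$ by a subgroup of $\mu$, and $\G$ is finitely generated. So the number of generators of $\Delta$ is bounded independently of $q$, and hence so is the order of $\wh\G_1/\Phi C_0$.

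Thus the finite group $\wh\G/\Phi N_q$ contains $Y_q$ with index $O(|q|^6)$, and reduction modulo $q^2$ is defined on its quotient by $Y_q$. Fix elements $x,z$ of this finite group which commute modulo $Y_q$, with $\bar x$ of trace $t_q$ and $\bar z$ a non-square in its centraliser. It is enough to prove the following:
\begin{quote}
the proportion of $c\in Y_q$ such that $xc$ commutes with an element of $zY_q$ is at most $2^{-(|q|-1)/4e}$.
\end{quote}
If $u$ is an eigenvalue of $\bar z$, then $\pm u\notin\langle\zeta\rangle$, so that
\begin{equation}\label{moves}
u^2\notin\langle\zeta^2\rangle.
\end{equation}

($2^o$) \emph{The non-abelian case.} Here $Y_q=\prod_{i\in\cN_q}F_i$. The set $I$ is a single orbit, $\wt G_q$ is normal, and $q$ is active. So no $N\in\cN$ is fixed by $\wt G_q$. By Lemma \ref{local}, the stabiliser of $N$ in $\wt G_q$ maps to a proper subgroup of $\SL_2(K_q)$. This subgroup contains $\cK$, so equals $\cK$. The stabiliser of $kaN$ therefore maps onto $ka\cK(ka)^{-1}$. Intersecting with $\cK$ and reducing modulo $q$ gives a Borel subgroup. We obtain a $\wt\G$-equivariant surjection $\cN_q\to\mathbb P^1(\F_q)$.

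Away from its two fixed points, $\bar x$ has $(|q|-1)/e$ cycles on $\mathbb P^1(\F_q)$, and by (\ref{moves}) none is preserved by $\bar z$. So $z$ moves at least this many cycles of $x$ on $\cN_q$. We can then choose at least $(|q|-1)/3e$ disjoint pairs $(\omega,z\omega)$ of distinct cycles.

For each pair, pick $i\in\omega$. Let $h$ and $h'$ be the automorphisms of $F_i$ and $F_{zi}$ induced by $(xc)^{\#\omega}$. For random $c$, each is uniformly distributed in a coset of the group of inner automorphisms. Each depends only on the coordinates of $c$ in its own cycle, so all these automorphisms are independent.

If $xc$ commutes with an element of $zY_q$, then $h'$ is conjugate to $zhz^{-1}$ by an inner automorphism. The class of an automorphism $\sigma$ of $F$ under inner automorphisms has $\#F/\#F^\sigma$ elements. A finite group with a fixed point free automorphism is solvable \cite{Ro}, so $\#F^\sigma\geq2$. Each pair thus contributes a factor of at most $1/2$, which suffices.

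($3^o$) \emph{The abelian case.} Let $W$ be the span of the characters $C_0\to\F_\ell$ with kernel in $\cN$. It is fixed pointwise by $\wt\G_0$. It is not fixed pointwise by $\wt G_q$, since $q$ is active and $\wt G_q$ is normal. The dual of $Y_q$ is $V=\sum_{k\in\wt\cK}kaW$, and $\wt\G_1$ acts trivially on it.

The requirement that $xc$ commute with an element of $zY_q$ determines $(z^{-1}-1)c$ modulo $(x-1)Y_q$. So the proportion to be estimated is at most $\ell^{-\rho}$, where $\rho$ is the rank of $z-1$ on the space $V^x$ of fixed vectors. To bound $\rho$, extend scalars to $\overline{\F}_\ell$. After conjugating $x$ and $z$ by $\wt\cK$, we may assume that $x\equiv{\rm diag}(\xi,\xi^{-1})$ modulo $q^2$. Then $z$ is diagonal modulo $q^2$ as well.

The lift of the upper unitriangular subgroup of $\cK$ acts on $V$ through $O_q/q^2$. The subgroup $q/q^2$ acts non-trivially on $aW$. Indeed, otherwise $W$ would be fixed by $\wt\cK$ and by an element of $\wt G_q$ not lying over $\cK$, and hence by $\wt G_q$. So $V$ contains a character $\psi$ of $O_q/q^2$ which is non-trivial on $q/q^2$.

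For a square $s\in(O_q/q^2)^\times$, let $V_s$ be the eigenspace of the character $\psi(s\,\cdot)$. These characters are distinct. Diagonal matrices permute the $V_s$ transitively, so all of them are non-zero. The element $x$ permutes them in cycles whose length $j$ is the order of $\xi^2$. This is a multiple of $e$.

We claim that $x^j$ acts trivially on $V$. Write the image of $x$ in $\wt\G/\wt\G_1$ as $kx'$, where $k\in\wt\cK$ and $x'$ has trivial $q$-component. Then $x'^j\in\Delta$. Modulo $\wt\cK_2$, the element $k^j$ is an element of $\wt\cK$ lying over $\pm1$. Such an element is central in $\wt G_q$ and fixes $W$, so it fixes $V$. This proves the claim.

Each cycle therefore contributes a non-zero summand to $(\bigoplus V_s)^x$. Reducing $s$ modulo $q$, we see that there are at least $(|q|-1)/2e$ cycles, and by (\ref{moves}) that $z$ preserves none of them. Hence $\rho\geq(|q|-1)/4e$.
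\end{proof}

\subsection{Units in a Family of Quadratic Extensions.}

\begin{notation}\label{not:family}
Fix $\Sigma\supseteq S$ as in Section 2, containing the primes where $B$ ramifies, and so large that $\sum_{p\notin\Sigma}|p|^{-2}<1/8$. Define a box $\Omega$ as follows.
\begin{itemize}
\item For $v\in S_0$, $\Omega_v$ is a ball about $1$ whose closure omits $0$.
\item For $v\in S\setminus S_0$, $\Omega_v=(-1,1)$.
\item For $v\in\Sigma\setminus S$, $\Omega_v$ is a residue class of $t\in O_v$ such that $X^2-tX+1$ is irreducible modulo $v$.
\end{itemize}
Let $\lambda$ run through a sequence with $\lambda_v=1$ for $v\notin S_0$ and $|\lambda_v|_v\to\infty$ for each $v\in S_0$. Put $T=|\lambda|$.

For $t\in R\cap\lambda\Omega$ and $T$ large, we have $t\in O_S$ and $|t\pm2|\asymp T$. Suppose that $t^2-4$ is square-free in $R$. Then $E_t=K(\xi)$, where $\xi^2-t\xi+1=0$, is a quadratic extension. It is split at the places in $S_0$, and at no other place in $\Sigma$. Its ring of $S$-integers is $O_t=O_S[\xi]$. Its character $\chi_t$ has conductor of norm $\asymp T^2$.

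Let $q_1,\dots,q_m\in\mathcal Q\setminus\Sigma$ be distinct, with $|q_j|\geq m$, and let $\fq$ be their product. Put
\[\cA=\{t\in R\cap\lambda\Omega:\ t\equiv t_{q_j}\ ({\rm mod}\ q_j)\text{ for all }j\},\qquad A=T/|\fq|.\]
Call $t\in\cA$ \emph{good} if $t^2-4$ is square-free in $R$ and some unit of norm one in $O_t$ is a non-square modulo a prime above some $q_j$. Note that each $q_j$ splits in $E_t$.

In the rest of this section, implied constants do not depend on $m$ or on the $q_j$. The rate in $o(\cdot)$, and the meaning of ``$T$ large'', may depend on them.
\end{notation}

\begin{proposition}\label{units}
There are $m\geq1$ and $c>0$ such that, for every choice of $q_1,\dots,q_m$ and all large $T$, at least $cA$ elements $t\in\cA$ are good and satisfy $L(1,\chi_t)\geq c$.
\end{proposition}

\begin{proof}
($1^o$) Let $\cA_1$ be the set of $t\in\cA$ such that $t^2-4$ is square-free and $t-2$ has a prime factor $\fp$ with $T^{9/10}<|\fp|\leq T^{19/20}$. Such a factor is unique. For a given $\fp$, Lemma \ref{sieve}(1) gives $(\kappa+o(1))A/|\fp|$ elements $t\in\cA$ with $\fp\mid t-2$. Among these, the proportion with $p^2\mid t^2-4$ for some $|p|\leq T^{1/100}$ is at most $1/4+o(1)$. The total number of $t$ with $p^2\mid t^2-4$ for a larger $p$ is
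\[\ll\sum_{T^{1/100}<|p|\ll T^{1/2}}(1+T/|p|^2)=o(T).\]
Since $\sum1/|\fp|\to\log(19/18)$, we get $\#\cA_1\geq c_1A$ with $c_1>0$.

($2^o$) Let $z=T^\beta$ with $0<\beta\leq\beta_0/5$. The \emph{smooth part} of a square-free element is the product of its prime factors of norm at most $z$. We have
\[\sum_{t\in\cA}\ \sum_{p\mid t^2-4,\ |p|\leq z}\log|p|\ll\beta A\log T.\]
So we may fix $\beta$ such that the smooth part of $t^2-4$ has norm at most $T^{1/12}$ for all but $c_1A/5$ elements of $\cA_1$. Constants may now depend on $\beta$.

Let $P_t=\sum\big(\frac{t^2-4}{p}\big)/|p|$, summed over the primes $p\nmid\fq$ of $R$ with $|p|\leq z$. The sum of $\big(\frac{t^2-4}{p}\big)$ over $t$ modulo $p$ is $-1$. Hence Lemma \ref{sieve}(1) gives
\[\sum_{t\in\cA}P_t^2\ll A+z^2A^{1-\delta}\ll A.\]
So $P_t=O(1)$ for all but $c_1A/5$ elements of $\cA_1$. Since $\sum1/|q_j|\leq1$, we have $P(T^3,\chi_t)=P_t+O(1)$. For these $t$, Lemma \ref{Lvalue}(2) gives $L(1,\chi_t)\gg1$, unless $\chi_t$ is the exceptional character. In that case $\fp$ is one of at most three primes dividing its conductor, which leaves $O(T^{1/10})$ values of $t$.

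We are left with a set $\cA_2\subseteq\cA_1$ of at least $c_1A/2$ elements, on which the smooth part has norm at most $T^{1/12}$ and $L(1,\chi_t)\gg1$.

($3^o$) Suppose that $t\in\cA_2$ is not good. We claim that $t^2-4$ has a divisor $d\in R$, not a square in $K$, with $|d|\leq T^{2/3}$ and such that
\begin{enumerate}
\item[(a)] $d$ is a non-zero square modulo each $q_j$;
\item[(b)] if $p\mid t^2-4$ and $p\nmid d$, then $d$ is a square modulo $p$;
\item[(c)] if $p\mid d$, then $(4-t^2)/d$ is a non-zero square modulo $p$.
\end{enumerate}
By Hilbert's Theorem 90, an element of norm one in $E_t$ has the form $\eta=\alpha/\bar\alpha$. Put $\nu(\eta)=\alpha\bar\alpha\in K^\times/K^{\times2}$. Since $\eta=\alpha^2/\alpha\bar\alpha$, the kernel of $\nu$ consists of the squares of elements of norm one. The group $U$ of units of norm one in $O_t$ has rank $\#S_0\geq2$ and contains $-1$. Therefore
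\begin{equation}\label{eight}
\#\nu(U)=[U:U^2]\geq8.
\end{equation}
Taking $\alpha=1\pm\xi$ gives $\nu(\pm\xi)=2\pm t$. These two classes generate a group of order at most $4$. Choose $\eta\in U$ with $\nu(\eta)$ outside this group, and let $d\in R$ be a square-free representative of $\nu(\eta)$.

If $p\nmid t^2-4$, then $p$ is unramified, and $\alpha$ has the same valuation at the primes above $p$ because $\eta$ is a unit. So $p\nmid d$, and we conclude that $d\mid t^2-4$. Multiplying $\eta$ by $\pm\xi$ replaces $\gcd(d,t\pm2)$ by the complementary divisor of $t\pm2$. We may thus assume that $\fp\nmid d$ and $|\gcd(d,t+2)|\leq|t+2|^{1/2}$. Then $|d|\ll T^{3/5}$, and $d$ is still not a square.

As $d$ is a norm from $E_t$, the Hilbert symbol $(d,t^2-4)_p$ is trivial. This gives (b) and (c). At $q_j$, write $\alpha=(\alpha_1,\alpha_2)$. The first coordinate of $\eta$ is $\alpha_1/\alpha_2$, which equals $d$ up to squares. Since $t$ is not good, (a) follows.

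($4^o$) Fix $d$, up to squares of units. We count the $t\in\cA_2$ to which it is attached. Let $d'$ be the smooth part of $d$; we may assume $|d'|\leq T^{1/12}$. For $p\mid d'$, condition (c) leaves $|p|-1$ classes for $t$ modulo $p^2$. There are at most $1/\beta$ other primes dividing $d$, and each leaves two classes modulo $p$. So $t$ lies in $O(|d'|)$ classes modulo $\fq dd'$.

In each class we have $X=A/|dd'|\geq T^{1/5}$, so $z\leq X^{\beta_0}$. By (b), $t\not\equiv\pm2$ modulo any $p$ with $\big(\frac dp\big)=-1$. By (a), these primes do not divide $\fq d$. Lemma \ref{sieve}(2) now bounds the number of $t$ by
\begin{equation}\label{fixedd}
O\Big(\frac{A}{|d|}\,\Pi(d,z)\Big),\qquad\text{where }\ \Pi(d,z)=\prod_{|p|\leq z,\ (\frac dp)=-1}\Big(1-\frac2{|p|}\Big).
\end{equation}

($5^o$) It remains to sum over $d$. For each fixed non-square $d$ we have $\Pi(d,z)\to0$. So those $d$ with $|d|$ below any bound depending on $\fq$ contribute $o(A)$.

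Consider a range $D\leq|d|<2D$ with $D\leq T^{2/3}$ and $D$ large in terms of $\fq$. Put $y=D^\beta\leq z$. The character $\chi$ of $K(\sqrt d)$ has conductor of norm $O(D)$. Lemma \ref{Lvalue}(1) and Mertens' estimate give $P(z,\chi)-P(y,\chi)\leq O(1)$. Also $d$ has only $O(1)$ prime factors of norm above $y$. Hence
\[\Pi(d,z)\ll\Pi(d,y)\,\frac{\log y}{\log z}.\]
By the unit theorem, these $d$ can be chosen in $\lambda'\Omega'$, where $\Omega'$ is a fixed box and $|\lambda'|=D$. By (a), they lie in at most $2^{-m}|\fq|$ classes modulo $\fq$. In each class, apply Lemma \ref{sieve}(2) with $h_p$ equal to $2/|p|$ on non-squares and to $0$ elsewhere. Here $\bar h_p=1/|p|-1/|p|^2$, and leaving out the $q_j$ costs a bounded factor. We get
\[\sum_d\Pi(d,y)\ll2^{-m}D/\log y.\]
By (\ref{fixedd}), the range contributes $O(2^{-m}A/\log z)$. There are $O(\log z)$ dyadic ranges. So the number of $t\in\cA_2$ which are not good is $O(2^{-m}A)+o(A)$. For a suitable $m$ this is less than $c_1A/4$.
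\end{proof}

\subsection{Elements with a Given Trace.}

We now pass from traces to elements of $\G$. Let $a_\lambda\in G_S$ have component ${\rm diag}(\lambda_v,\lambda_v^{-1})$ at $v\in S_0$, and $1$ elsewhere. The next lemma is the familiar relation between class numbers and volumes of closed orbits (compare \cite{ELMV}).

\begin{lemma}\label{lower}
There is a compact set $\Omega_1\subset G_S$ such that, for large $T$, each $t\in R\cap\lambda\Omega$ with $t^2-4$ square-free is the trace of $\gg TL(1,\chi_t)$ elements of $\G\cap\Omega_1a_\lambda\Omega_1$.
\end{lemma}

\begin{proof}
The field $E_t$ is non-split wherever $B$ ramifies, so we may embed it in $B$. Let $h_t$ and $R_t$ be the class number and the regulator of $O_t$. Consider the right $\cO$-ideal $\mathcal J=O_t\cO$, and let $\fa$ be an ideal of $O_t$. By Eichler's theorem (\cite{V}, Chapter 28), $\fa\mathcal J$ is principal if and only if $N_{E_t/K}(\fa)\,{\rm Nrd}(\mathcal J)$ is trivial in the ray class group of $O_S$ modulo the real places where $B$ ramifies.

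As $E_t/K$ ramifies at a finite prime, $E_t$ is not contained in the corresponding class field. So the norm maps the class group of $O_t$ onto this fixed finite group. Hence $\gg h_t$ classes $\fa$ satisfy $\fa\mathcal J=b\cO$ for some $b\in B^\times$. Each gives an element $\g=b^{-1}\xi b\in\G$ of trace $t$. If $b$ and $b'$ give elements conjugate under $\cO^\times$, then $b'\in E_t^\times b\cO^\times$, and the ideal classes coincide. So there are $\gg h_t$ conjugacy classes of such $\g$ under $\cO^\times$.

The group $\G^+=\cO^\times/O_S^\times$ is a co-compact lattice in $G^+=\prod_{v\in S_0}{\rm PGL}_2(K_v)$. Fix a compact set $\Omega_2$ with $\G^+\Omega_2=G^+$, and let $A^+$ be the diagonal subgroup. At the places in $S_0$, write $\g=ga_tg^{-1}$, where $g\in G^+$ and $a_t$ is diagonal with $a_ta_\lambda^{-1}$ bounded.

The orbit $\G^+gA^+$ is the quotient of $A^+$ by $O_t^\times/O_S^\times$, and its volume is $\gg R_t$. Indeed, on taking logarithms of absolute values, we are projecting the unit lattice of $O_t$ along the span of the fixed unit lattice of $O_S$; and the finite subgroups of $\G^+$ have bounded order.

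Every point of the orbit has a representative $g'\in\Omega_2$, and $g'a_tg'^{-1}$ is conjugate to $\g$ under $\cO^\times$. Representatives which give the same element differ by an element of the compact set $A^+\cap\Omega_2^{-1}\Omega_2$. So we obtain $\gg R_t$ distinct conjugates, all in $\Omega_1a_\lambda\Omega_1$ for a fixed compact $\Omega_1$. Finally, the class number formula gives $h_tR_t\gg TL(1,\chi_t)$.
\end{proof}

\begin{lemma}\label{upper}
If $\cB\subseteq\wh\G$ is closed and has Haar measure $b$, then
\[\limsup\ T^{-2}\,\#(\G\cap\cB\cap\Omega_1a_\lambda\Omega_1)\ll b,\]
with a constant independent of $\cB$.
\end{lemma}

\begin{proof}
A closed set is contained in a finite union of cosets of an open subgroup, of nearly the same measure. So it is enough to count in a coset $\g_0\G'$ of a subgroup of finite index. Fix a compact neighbourhood $O$ of the identity in $G_S$. Apply Lemma \ref{mixing} to the indicator functions of $\Omega_1O$ and $\Omega_1^{-1}O$. If $\g=\omega a_\lambda\omega'$ with $\omega,\omega'\in\Omega_1$, the integrand equals $1$ on $\omega(O\cap a_\lambda Oa_\lambda^{-1})$. This set has volume $\gg T^{-2}$. The limit in Lemma \ref{mixing} is $O(1/[\G:\G'])$.
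\end{proof}

\begin{proof}[Proof of Theorem \ref{quaternion}]
Take $m$ as in Proposition \ref{units}, and any $q_1,\dots,q_m$ as in Notation \ref{not:family}. Let $\cB$ be the closed set of $x\in\wh\G$ which have trace $t_{q_j}$ modulo $q_j$ for every $j$, and are $q_j$-special for some $j$. The trace conditions define a union of cosets of $C_0$, of measure $\prod(|q_j|-1)^{-1}\ll1/|\fq|$. By Proposition \ref{small}, $\cB$ has measure $\ll\sum_j\epsilon(q_j)/|\fq|$.

If $\g\in\G$ has good trace, then $\g\in\cB$, because the units of norm one in $O_S[\g]$ lie in $\G$ and commute with $\g$. By Proposition \ref{units} and Lemma \ref{lower}, there are $\gg T^2/|\fq|$ such $\g$ in $\Omega_1a_\lambda\Omega_1$. Lemma \ref{upper} now gives
\[\sum_{j=1}^m\epsilon(q_j)\gg1,\]
with a constant independent of the $q_j$. But $\mathcal Q$ is infinite and $\epsilon(q)\to0$. This contradiction shows that $C_0=1$.
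\end{proof}

\section{Proof of the main result (Theorem \ref{main})}

\subsection{The Subgroups Attached to Two Involutions.}

Over $\overline K$, identify $G$ with $\SL_n$. Then $\theta$ is conjugation by a matrix $r$ with $r^2=1$, whose $(-1)$-eigenspace has dimension $k$, where $1\leq k\leq n/2$. For $g\in G$ put
\[\g(g)=\theta(g)^{-1}g=r\cdot g^{-1}rg.\]
This element is conjugate to its inverse, and it fixes a subspace of dimension $n-2k$. Call $g$ \emph{generic} if the remaining $2k$ eigenvalues are distinct and different from $\pm1$. We write them as $\xi_1^{\pm1},\dots,\xi_k^{\pm1}$.

For generic $g$, let $V_i$ be the sum of the eigenlines of $\xi_i$ and $\xi_i^{-1}$. Put $H_g=\prod_i\SL(V_i)$, acting trivially on the fixed space. It contains $\g(g)$. The passage from $\g(g)$ to $H_g$ commutes with field automorphisms and with all automorphisms of $\SL_n$, including the inverse transpose. So if $g\in G(K)$, then $H_g$ is defined over $K$, and the Galois group permutes its factors as it permutes the roots of
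\[f_g(X)=\prod_i(X-\xi_i-\xi_i^{-1})\in K[X].\]
If $f_g$ is irreducible, it follows that $H_g=R_{E/K}\SL_1(B)$, where $B$ is a quaternion algebra over the field $E=K[X]/(f_g)$.

\begin{lemma}\label{ranktwo}
Let $\g_0\G'$ be a coset of a subgroup of finite index in $\G$. Suppose that every $g\in\g_0\G'$ is generic, with $f_g$ irreducible. Then $\rank_SH_g\geq2$ for some $g\in\g_0\G'$.
\end{lemma}

\begin{proof}
For $v\in S$, take a $K_v$-split torus inverted by $\theta$, of the largest dimension $\rho_v$. Its weights in the standard representation are stable under change of sign and span a space of dimension $\rho_v$. So it contains an element $a_v$ whose eigenvalues have absolute values $\alpha_1\geq\dots\geq\alpha_n$, among which there are at least $\rho_v$ distinct numbers greater than $1$.

Put $a=(a_v)$, and let $O$ be a small neighbourhood of the identity in $G_S$. By Lemma \ref{mixing}, the coset contains some $g\in Oa^jO$ for every large $j$. Then $\g(g)$ is conjugate to $a^jua^ju'$ with $u,u'$ close to the identity. At $v$, its trace on the $i$-th exterior power is $O((\alpha_1\cdots\alpha_i)^{2j})$. When $\alpha_i>\alpha_{i+1}$ the trace has exactly this order, since $a_v$ then has a single dominant eigenline in that exterior power. By the Newton polygon, the eigenvalues of $\g(g)$ have absolute values $\asymp\alpha_i^{2j}$.

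For large $j$, then, at least $\rho_v$ distinct absolute values greater than $1$ occur. A place of $E$ above $v$ accounts for at most one of them, and for none if $B$ ramifies there. Hence $B$ splits at no fewer than $\sum\rho_v\geq2$ places above $S$.
\end{proof}

\subsection{The Isotropy Group of an Element of the Congruence Kernel.}

The automorphism $\theta$ extends to $\wh G$, and it preserves $C_0$ and each $\wt G_q$.

\begin{notation}\label{not:q}
Let $q\notin S$ be a prime such that $G\simeq\SL_n$ over $K_q$ and $r$ may be taken in $\GL_n(K_q)$. Choose a field $L$ of degree $k$ over $K_q$. Write $K_q^n=L\oplus L\oplus K_q^{n-2k}$ in such a way that $r$ interchanges the first two summands and fixes the third. For $s\in L^\times$ put $\tau(s)={\rm diag}(s,s^{-1},1)$, so that $\g(\tau(s))=\tau(s^2)$. Let $y=\tau(\varpi)$, where $\varpi$ is a uniformiser of $K_q$.

Let $w\geq1$ be divisible by the number of roots of unity in every extension of $K$ of degree $k$.
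\end{notation}

\begin{lemma}\label{onelift}
For every $c\in C_0$, the element $x=\theta(c)^{-1}c$ commutes with an element of $\wh G$ lying over $y^w\in G(K_q)$.
\end{lemma}

\begin{proof}
Let $U$ be an open subgroup of $\wh\G$, and $\mathcal V$ a compact neighbourhood of $y^w$ in $G(K_q)$. Choose $s\in L^\times$ close to $1$, such that $\tau(s)$ is generic and lies in $\pi(U)$.

Let $g\in G(K_q)$ be close to $\tau(s)$. By Krasner's lemma, $g$ is generic and $f_g$ is irreducible over $K_q$. Moreover the characteristic polynomial of $\g=\g(g)$ factors over $K_q$ as $(X-1)^{n-2k}f_+f_-$, with $f_\pm$ close to the minimal polynomial of $s^{\pm2}$. Let $y_g$ act by $\varpi^{\pm1}$ on $\ker f_\pm(\g)$, and trivially on the fixed space of $\g$. Then $y_g\in H_g(K_q)$ commutes with $\g$. It is close to $y$, so we may assume that $y_g^w\in\mathcal V$.

These conditions on the $q$-component hold on a non-empty open subset of $cU$. By Lemma \ref{ranktwo}, this subset contains some $g\in\G$ with $\rank_SH_g\geq2$. Write $H_g=R_{E/K}\SL_1(B)$. Let $S_1$ consist of the places of $E$ above $S$, other than the finite places where $B$ ramifies. Then $S_1$ is admissible for $\SL_1(B)$. The group is compact at the omitted places, so its $S_1$-arithmetic subgroups are commensurable with $H_g(K)\cap\G$. The inclusion of $H_g(K)$ in $G(K)$ therefore extends to a continuous homomorphism $\wh H_g\to\wh G$ of arithmetic completions.

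By Theorem \ref{quaternion} (or by \cite{S1} if $B$ is split) and Theorem \ref{PR}(1), the congruence kernel in $\wh H_g$ is central, of order dividing $w$. Lift $y_g$ to $\hat y\in\wh H_g$. The commutator $[\hat y,\g]$ lies in that kernel, so $\hat y^w$ commutes with $\g$. Thus, in $\wh G$, the element $\g(g)$ commutes with an element of the compact set $\pi^{-1}(\mathcal V)$.

Now let $U$ and $\mathcal V$ shrink. Then $g\to c$ and $\g(g)\to x$, and the lemma follows by compactness.
\end{proof}

\begin{proposition}\label{isotropy}
For every $c\in C_0$, the image in $\wt G$ of the centraliser of $\theta(c)^{-1}c$ contains $\wt G_q$.
\end{proposition}

\begin{proof}
Let $Z\simeq\GL_k(K_q)\times\GL_{n-k}(K_q)$ be the centraliser of $r$. The decomposition in Notation \ref{not:q} may be moved by any $h\in Z$, so Lemma \ref{onelift} holds for every $hy^wh^{-1}$. Let $\mathcal I$ be the closed subgroup of $\SL_n(K_q)$ generated by these elements. By Lemma \ref{local}, it is enough to show that $\mathcal I=\SL_n(K_q)$.

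A proper connected algebraic subgroup of $\GL_n$ containing $Z$ preserves one of the two eigenspaces of $r$. No non-trivial power of $y$ preserves either. Hence the group $Z'$ generated by $Z$ and $y^w$ is Zariski dense in $\GL_n$.

The group $\mathcal I$ is a $p$-adic Lie group normalised by $Z'$. It contains $hy^wh^{-1}y^{-w}$ for all $h\in Z$, so its Lie algebra contains the non-zero $K_q$-subspace $(1-{\rm Ad}\,y^w){\rm Lie}(Z)$. The translates of this subspace under $Z'$ span an ideal, which must be $\mathfrak{sl}_n(K_q)$. So $\mathcal I$ is open. It contains $y^w$ and is therefore not compact. By Tits' theorem it is the whole group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $C_0\neq1$. In Notation \ref{not:Y} take $\cN=\{N,\theta N\}$, so that $\theta$ acts on $I$ and on $Y$. By Proposition \ref{active}, there is an active prime $q$ as in Notation \ref{not:q}.

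Observe that if $\wt G_q\rtimes\langle\theta\rangle$ acts continuously on a Hausdorff space and $\theta$ acts trivially, then so does $\wt G_q$. Indeed, the kernel in $\wt G_q$ is closed and normal, and contains every $\theta(u)^{-1}u$. Its image in $\SL_n(K_q)$ is thus non-central, and Lemma \ref{local} applies.

Suppose first that $F$ is non-abelian. If $\theta i\neq i$, choose $c\in C_0$ whose image in $Y$ has support $\{i\}$. Then $\theta(c)^{-1}c$ has support $\{i,\theta i\}$. By Proposition \ref{isotropy} this pair is preserved by $\wt G_q$, and by Lemma \ref{local} the point $i$ is fixed. So $\theta$ acts trivially on the set of points moved by $\wt G_q$. By our observation, that set is empty.

Suppose next that $F$ is abelian, and let $Y'$ be the space of vectors in $Y$ fixed by $\wt G_q$. Proposition \ref{isotropy} gives $(1-\theta)Y\subseteq Y'$. So $\theta$, and hence $\wt G_q$, acts trivially on $Y/Y'$. For $c\in Y$, the map $u\mapsto uc-c$ is then a homomorphism $\wt G_q\to Y'$. It is trivial by Lemma \ref{local}.

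In both cases $q$ is not active, a contradiction. Hence $C_0=1$, and $C=\mu$ is finite.
\end{proof}

\section{Applications (Proof of Theorems \ref{even} and \ref{unitary})}

It remains to find involutions of rank at least two.

\begin{proof}[Proof of Theorem \ref{even}]
By Theorem \ref{PR}(1) it is enough to prove centrality. By Theorem \ref{quaternion} we may assume that the degree $n$ is at least $4$. A division algebra over a number field is cyclic, so $D$ contains a quadratic field $K(r)$, with $r^2=b\in K^\times$. Let $\theta$ be conjugation by $r$.

For $v\in S$ write $D\otimes K_v=M_{m_v}(\Delta)$, with $\Delta$ a division algebra. If $b$ is a square in $K_v$, the two eigenspaces of $r$ have the same dimension, since $r$ has reduced trace zero; so $m_v$ is even. If $m_v$ is odd, it follows that $K_v(\sqrt b)$ is a field. It then embeds in $\Delta$, which has even degree.

Consider the block diagonal matrix with $\lfloor m_v/2\rfloor$ blocks $\left(\begin{smallmatrix}0&b\\1&0\end{smallmatrix}\right)$, followed by an entry $\sqrt b\in\Delta$ when $m_v$ is odd. It is conjugate to $r$. This follows by comparing eigenspaces if $b$ is a square, and from the Skolem--Noether theorem otherwise. It inverts the split torus ${\rm diag}(s_1,s_1^{-1},s_2,s_2^{-1},\dots)$. Hence
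\[\rank_S(G,\theta)\geq\sum_{v\in S}\lfloor m_v/2\rfloor.\]
We know that $\sum(m_v-1)\geq2$. So the right hand side is at least $2$, unless one $m_v$ equals $3$ and all the others equal $1$. At an archimedean place, $m_v$ is $n$ or $n/2$, and so is at least $2$. At a finite place in $S$ we also have $m_v\geq2$. The remaining case is therefore $K=\Q$, $S=\{\infty\}$, $D\otimes\R\simeq M_3(\mathbb H)$, which was excluded. Theorem \ref{main} now applies.
\end{proof}

Corollary \ref{SLn} is a special case. For Corollary \ref{products}, Margulis' arithmeticity theorem \cite{M} shows that the lattice comes from a quaternion algebra over a number field. We apply Theorem \ref{even} if this algebra is a division algebra, and \cite{S1} if it is split.

\begin{proof}[Proof of Theorem \ref{unitary}]
Let $K'$ be the centre of $D$, and $d$ its degree. Let $W\subset D^m$ be a non-degenerate subspace of dimension $\lfloor m/2\rfloor$. Let $r$ be $-1$ on $W$ and $1$ on $W^\perp$, and let $\theta$ be conjugation by $r$. The variety of such $W$ is $K$-rational, and the orbits of $G(K_v)$ on it are open. By weak approximation, we may prescribe the orbit of $W$ at each $v\in S$.

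If $v$ splits in $K'$, then $G(K_v)=\SL_{ms}(\Delta)$, where $M_s(\Delta)$ is a completion of $D$ above $v$. The $(-1)$-eigenspace of $r$ has dimension $\lfloor m/2\rfloor s$ over $\Delta$, and $\theta$ inverts a split torus of that dimension.

If $v$ does not split in $K'$, then $G(K_v)$ is the special unitary group of a form in $md$ variables over $K'\otimes K_v$, of Witt index $\rho$, say. We may take for the $(-1)$-eigenspace any non-degenerate subspace of dimension $k=\lfloor m/2\rfloor d$. Choose it so that $r$ interchanges the two isotropic basis vectors in each of $\min(\rho,k)$ orthogonal hyperbolic planes. Then $\theta$ inverts a split torus of dimension $\min(\rho,k)$.

So each $v\in S$ at which $G$ is isotropic contributes at least $1$ to $\rank_S(G,\theta)$. Suppose that there is only one such $v$, so that $G(K_v)$ has rank at least two. In the non-split case $md\geq4$, and hence $k\geq2$. In the split case $\lfloor m/2\rfloor s\geq2$, unless $m=3$ and $s=1$, which was excluded. Thus $\rank_S(G,\theta)\geq2$, and Theorem \ref{main} applies.
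\end{proof}

\section{The rank one case}

The rank hypothesis in Theorem \ref{quaternion} was used only in (\ref{eight}). If $B$ splits at just one place in $S$, then $[U:U^2]=4$. The classes of $\pm\xi$ then account for all the units modulo squares, and no $t$ is good. The conclusion fails too: arithmetic Fuchsian and Kleinian groups have infinite congruence kernel (see \cite{L} for the latter).

This also explains the cases excluded from Theorems \ref{even} and \ref{unitary}. There $G$ has rank two, but the subgroups $H_g$ have rank at most one, so they have no rigidity to pass on. Serre's conjecture predicts a finite congruence kernel in those cases as well, and we have not proved it.

\end{document}
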